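\documentclass[11pt,a4paper,fleqn]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Inf}{{\rm Inf}}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}{\vrule width6pt height6pt depth0pt}\par\medskip}

\begin{document}

\title{\textbf{The optimal invariance principle for multilinear polynomials}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sharp rate in the invariance principle of Rotar' and of Mossel, O'Donnell and Oleszkiewicz. If a multilinear polynomial of degree $d$ has all its influences bounded by $\tau$, then replacing independent inputs having enough moments by Gaussian ones moves its law by $O(\sqrt\tau)$ in Wasserstein distance. The best exponent of $\tau$ in Kolmogorov distance is shown to be $1/(2d)$. As an application, we extend the optimal fourth moment theorem to homogeneous sums.
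\end{abstract}

\section{Introduction and main result}

Let $X=(X_1,\dots,X_n)$ be a vector of independent centered random variables with unit variance, and let $G=(G_1,\dots,G_n)$ be a standard Gaussian vector. Consider a multilinear polynomial of degree at most $d$, together with its {\it influences}:
\[
Q(x)=\sum_{|T|\leq d}c_T\prod_{i\in T}x_i,\qquad \Inf_i=\sum_{T\ni i}c_T^2,\qquad \tau=\max_{1\leq i\leq n}\Inf_i .
\]
This paper gives a sharp form of the following classical result.

\begin{thm}[Invariance principle \cite{MOO,OD,Rotar}]\label{t:moo}
Assume that ${\rm Var}\,Q(G)=1$ and $\max_i\|X_i\|_3\leq B$. Then, for some $C=C(d,B)$,
\begin{equation}\label{e:moo}
W_1(Q(X),Q(G))\leq C\tau^{1/6},\qquad d_{Kol}(Q(X),Q(G))\leq C\tau^{1/(6d+2)}.
\end{equation}
If moreover $E[X_i^3]=0$ and $\|X_i\|_4\leq B$ for all $i$, the exponents improve to $1/4$ and $1/(4d+1)$.
\end{thm}

Here the {\it Wasserstein distance} $W_p(Y,Y')$ is the infimum of $\|Y-Y'\|_p$ over all couplings of the two laws, and the {\it Kolmogorov distance} is
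\[
d_{Kol}(Y,Y')=\sup_{y\in\R}\big|P[Y\leq y]-P[Y'\leq y]\big|.
\]

Theorem \ref{t:moo} goes back to Rotar' \cite{Rotar}. The form above comes from \cite[Section 3]{MOO} and \cite[Section 11.6]{OD}, where Lindeberg's replacement method is combined with hypercontractivity. The principle underlies the Majority is Stablest theorem \cite{MOO} and the universality of Wiener chaos \cite{NPR}.

\medskip

It is natural to ask for the true exponents in \eqref{e:moo}. For $d=1$, the Berry--Esseen theorem and its transport versions \cite{Bobkov,Rio} give the rate $\sqrt\tau$, so that Theorem \ref{t:moo} loses a square root even for Rademacher variables. For general $d$, an example of Kane \cite{Kane17} shows that the Kolmogorov exponent cannot exceed $1/(2d)$.

Sharper bounds are known under further structural assumptions: for quadratic forms with conditions on the spectrum \cite{GT}, for polynomials with a regular diffuse decomposition \cite{Kane17}, and near a Gaussian limit \cite{DP,MPS}. When only three moments are assumed, exponents as poor as those in \eqref{e:moo} do occur for polynomials of independent vectors \cite{HAO}. For maxima of linear forms, a similar gap between $n^{-1/4}$ and $n^{-1/2}$ was recently narrowed in \cite{GZ} and closed, up to logarithms, in \cite{CCKK,LM}. To our knowledge, the question for general multilinear polynomials has remained open, even on the discrete cube. Our main result answers it.

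\begin{thm}[Optimal invariance principle]\label{t:1}
Fix integers $d\geq1$ and $p\geq2$, and assume that $\max_i\|X_i\|_{128dp(p+3)}\leq B$. There is a constant $C=C(d,p,B)$ such that every multilinear polynomial $Q$ of degree at most $d$ satisfies
\begin{equation}\label{e:main}
W_p(Q(X),Q(G))\leq C\sqrt\tau
\end{equation}
and, if ${\rm Var}\,Q(G)=1$,
\begin{equation}\label{e:kol}
d_{Kol}(Q(X),Q(G))\leq C\,\tau^{1/(2d+2/p)}.
\end{equation}
Conversely, let the $X_i$ be Rademacher variables. Among polynomials of degree at most $d$, with unit variance and arbitrarily small $\tau$, some satisfy $W_1(Q(X),Q(G))\geq c\sqrt\tau$ and some satisfy $d_{Kol}(Q(X),Q(G))\geq c\,\tau^{1/(2d)}$, where $c=c(d)>0$.
\end{thm}

Thus \eqref{e:main} is optimal up to the constant. For inputs with bounded moments of every order, \eqref{e:kol} gives every exponent below $1/(2d)$, and no exponent above $1/(2d)$ is possible. Neither symmetry of the inputs nor non-degeneracy of $Q$ is required. We do not decide whether the endpoint $1/(2d)$ itself is attained, and we have not tried to optimise the constants or the number of moments.

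\medskip

The guiding idea is taken from the optimal fourth moment theorem of Nourdin and Peccati \cite{NP15}. They remove a square root from a bound for non-smooth test functions by leaving the first error term unestimated and integrating it by parts twice more. What permits the iteration there is Stein's equation, and none is available for a general target $Q(G)$. The usual substitute, integration by parts along $\nabla Q/|\nabla Q|^2$, is singular at the critical points of $Q$. We replace it by a division theorem (Proposition \ref{p:div}), which is the main new ingredient. It provides vector fields $w_i$ with $\partial_iQ=\langle w_i,\nabla Q\rangle$, whose {\it joint} Sobolev norms are bounded in terms of the degree alone.

\medskip

Section \ref{s:pre} collects the tools and proves the division theorem. Section \ref{s:proof} is devoted to Theorem \ref{t:1}, and Section \ref{s:app} to the normal approximation of homogeneous sums.

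\section{Notation and preliminaries}\label{s:pre}

We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, $N$ for a standard Gaussian variable, $H_j$ for the $j$th monic Hermite polynomial and $e_j$ for the $j$th elementary symmetric polynomial. Constants may change from line to line, and never depend on the number of variables.

\subsection{Polynomials in independent variables}

Let $s\geq2$, and let $Z_1,\dots,Z_n$ be independent and centered, with unit variance and $\|Z_i\|_s\leq B$. By {\it hypercontractivity} (see \cite{MOO,NPR}), every multilinear $Q$ of degree at most $d$ satisfies
\begin{equation}\label{e:hyp}
\|Q(Z)\|_s\leq C(d,s,B)\,\|Q(Z)\|_2 .
\end{equation}
A {\it Gaussian polynomial} is a polynomial, not necessarily multilinear, in a standard Gaussian vector. If $F$ is one, of degree at most $q$ and possibly vector-valued, then $\|F\|_s\leq(s-1)^{q/2}\|F\|_2$ and $\|F\|_2\leq C(q)\|F\|_1$. If $F$ is real-valued and non-zero, the {\it Carbery--Wright inequality} \cite{CW} states that
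\begin{equation}\label{e:cw}
P\big[|F|\leq\varepsilon\|F\|_2\big]\leq Cq\,\varepsilon^{1/q},\qquad\varepsilon>0 .
\end{equation}

\subsection{Malliavin operators}

We only need Malliavin calculus on $\R^m$, equipped with the standard Gaussian measure $\gamma_m$; see \cite[Chapter 1]{Nualart}. The derivative $D$ is the gradient, and $\mathbb D^{J,s}$ is the Sobolev space with norm $\|F\|_{J,s}=(\sum_{j\leq J}\|D^jF\|_s^s)^{1/s}$. The divergence $\delta$ is the adjoint of $D$, and
\begin{equation}\label{e:ipp}
E[\langle DF,w\rangle]=E[F\,\delta w],\qquad \delta(Fw)=F\,\delta w-\langle DF,w\rangle .
\end{equation}
For $1<s<\infty$, {\it Meyer's inequality} \cite[Proposition 1.5.7]{Nualart} reads
\begin{equation}\label{e:meyer}
\|\delta w\|_{J,s}\leq C(J,s)\,\|w\|_{J+1,s}.
\end{equation}
It also holds for a family $w=(w_i)$ of vector fields, with $\delta w=(\delta w_i)$ and Euclidean norms in $i$. Gaussian polynomials of degree at most $q$ satisfy $\|D^jF\|_s\leq C(q,j,s)\|F\|_s$. They also act as multipliers, in the following standard sense.

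\begin{lemma}\label{l:mult}
If $F$ is a real Gaussian polynomial of degree at most $q$, and $\Phi\in\mathbb D^{q+2,2}$ is vector-valued, then $\|F\Phi\|_2\leq C(q)\|F\|_2\|\Phi\|_{q+2,2}$.
\end{lemma}
{\it Proof}. It suffices to treat real $\Phi$. Let $\Phi_j$ be its projection on the $j$th Wiener chaos. By H\"older's inequality and hypercontractivity,
\[
\|F\Phi_j\|_2\leq\|F\|_{2j+4}\|\Phi_j\|_{2+2/(j+1)}\leq e\,(2j+3)^{q/2}\|F\|_2\|\Phi_j\|_2 .
\]
Sum over $j$, then use Cauchy--Schwarz and $\sum_j(1+j)^{q+2}\|\Phi_j\|_2^2\leq C\|\Phi\|_{q+2,2}^2$.\qed

\subsection{Transport along a curve of laws}

By a {\it test function} we mean a function $f:\R\to\R$ with $f'\in C_c^\infty$. The next lemma is the one-dimensional case of a familiar principle; see e.g. \cite{OV}.

\begin{lemma}\label{l:flow}
Let $Y_t$, $0\leq t\leq1$, have distribution functions $\Psi_t(y)$ that are $C^1$ in $(t,y)$, with $\partial_y\Psi_t>0$. Suppose that $\frac{d}{dt}E[f(Y_t)]=E[f'(Y_t)V_t]$ for all test functions $f$ and all $t\in(0,1)$. Then $W_p(Y_0,Y_1)\leq\int_0^1\|V_t\|_p\,dt$.
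\end{lemma}
{\it Proof}. We have $\frac d{dt}E[f(Y_t)]=-\int f'\,\partial_t\Psi_t$. Hence $-\partial_t\Psi_t/\partial_y\Psi_t=E[V_t\,|\,Y_t=y]$ for almost every $y$. Evaluated at $y=\Psi_t^{-1}(v)$, the left-hand side is $\partial_t\Psi_t^{-1}(v)$. So $\|\partial_t\Psi_t^{-1}\|_{L^p(0,1)}\leq\|V_t\|_p$, and we integrate in $t$.\qed

\subsection{A division theorem}

Given a polynomial map $A$, we look for a regular matrix field $\Pi$ of bounded Hilbert--Schmidt norm such that $\Pi A=A$. The identity matrix is too large, and $AA^T/|A|^2$ is singular at the zeros of $A$.

\begin{prop}[Dimension-free division]\label{p:div}
Let $q,J\geq1$ be integers and let $s\geq2$. For every $m$ and every polynomial map $A:\R^m\to\R^m$ of degree at most $q$, there is a field $\Pi\in\mathbb D^{J,s}$ of $m\times m$ matrices such that
\[
\Pi A=A\quad\gamma_m\mbox{-a.e.},\qquad \|\Pi\|_{J,s}\leq C(q,J,s).
\]
Moreover, $\Pi(x)$ is a Borel function of $x$ and of the coefficients of $A$.
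\end{prop}

The field $\Pi$ will be an average of projections with determinantal weights, as in volume sampling \cite{DRVW}. To estimate it we rotate Gaussian vectors, a device applied to polynomials by Kane \cite{Kane14}. We first need an elementary fact in fixed dimension. Let $\sigma$ be the uniform probability on the unit sphere $\mathbb S^k\subset\R^{k+1}$, equipped with its geodesic distance.

\begin{lemma}\label{l:sphere}
There is $C_0=C_0(k,q)$ such that, for every polynomial $\psi$ of degree at most $q$ on $\R^{k+1}$ and every $\varrho\in(0,1]$,
\[
\sigma\Big\{\eta\in\mathbb S^k:\ \max_{{\rm dist}(\eta',\eta)\leq\varrho}|\psi(\eta')|>C_0|\psi(\eta)|\Big\}\leq C_0\,\varrho .
\]
\end{lemma}
{\it Proof}. A non-zero trigonometric polynomial $\varphi$ of degree at most $q$ has the form $ce^{-iq\theta}\prod_l(e^{i\theta}-z_l)$, with at most $2q$ factors. Thus $|\varphi'/\varphi|\leq q+\sum_l|e^{i\theta}-z_l|^{-1}$, and the set $\{|\varphi'|>|\varphi|/\varrho\}$ has length at most $C\varrho$ in each period.

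The fields $L_{ab}=\eta_a\partial_b-\eta_b\partial_a$ do not increase degrees, and they generate $2\pi$-periodic flows preserving $\sigma$. Consequently $\sigma\{|L_{ab}\phi|>|\phi|/\varrho\}\leq C\varrho$ for every polynomial $\phi$ of degree at most $q$. Apply this to $\psi$ and to its iterated derivatives. Outside a set of measure $C\varrho$, every product $L$ of $j\leq2q$ fields $L_{ab}$ then satisfies $|L\psi(\eta)|\leq\varrho^{-j}|\psi(\eta)|$.

Fix such an $\eta$, and let $\varphi$ be the restriction of $\psi$ to a unit-speed great circle starting at $\eta$. This circle is an orbit of a combination of the $L_{ab}$ with coefficients in $[-1,1]$, so $|\varphi^{(j)}(0)|\leq C\varrho^{-j}|\psi(\eta)|$ for $j\leq2q$. These derivatives determine the trigonometric polynomial $\varphi$, whence $\|\varphi^{(2q)}\|_\infty\leq C\varrho^{-2q}|\psi(\eta)|$. Taylor's formula gives $|\varphi|\leq C|\psi(\eta)|$ on $[-\varrho,\varrho]$.\qed

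\noindent{\it Proof of Proposition \ref{p:div}}. We may assume that $A\neq0$. Fix an integer $k>Js$.

\smallskip
\noindent{\it Step 1: construction.} For an $m\times k$ matrix ${\bf y}$ with columns $y_1,\dots,y_k$, put
\[
M({\bf y})=E\big[A({\bf y}\zeta)A({\bf y}\zeta)^T\big],
\]
where $\zeta$ is standard Gaussian in $\R^k$. This matrix is positive semidefinite, is polynomial in ${\bf y}$, and satisfies $M({\bf y}O)=M({\bf y})$ for orthogonal $O$. Its range is the span of $\{A({\bf y}z):z\in\R^k\}$. This space contains $A(y_1)$ and has dimension at most $\binom{k+q}{q}$.

Let $r\geq1$ be the maximal rank of $M$. Let $e_j(M)$ be $e_j$ evaluated at the eigenvalues of $M$, and set
\[
\Delta=e_r(M),\qquad K=\sum_{j=1}^r(-1)^{j-1}e_{r-j}(M)M^j .
\]
Both are polynomials in ${\bf y}$ of degree at most $q_1=2q\binom{k+q}q$. Every non-zero eigenvalue $z$ of $M$ solves $\sum_{j=0}^r(-z)^je_{r-j}(M)=0$. Hence $K$ equals $\Delta$ times the orthogonal projection onto the range of $M$.

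With $g_2,\dots,g_k$ independent standard Gaussian vectors in $\R^m$, define the polynomials
\[
\bar\Delta(x)=E[\Delta(x,g_2,\dots,g_k)],\qquad \bar K(x)=E[K(x,g_2,\dots,g_k)] .
\]
Then $\bar\Delta>0$ almost everywhere, $|\bar K|\leq\sqrt r\,\bar\Delta$ and $\bar KA=\bar\Delta A$. We take $\Pi=\bar K/\bar\Delta$, with $\Pi=0$ where $\bar\Delta=0$. Only the Sobolev bound remains to be proved.

\smallskip
\noindent{\it Step 2: the denominator rarely varies fast.} Write $x_\theta=x\cos\theta+g\sin\theta$, with $g$ a further standard Gaussian vector. For $\varrho\in(0,1]$ and a constant $C_1$ to be chosen, let
\[
\mathcal S_\varrho=\Big\{x\in\R^m:\ \max_{|\theta|\leq\varrho}E[\bar\Delta(x_\theta)]>C_1\bar\Delta(x)\Big\}.
\]
We claim that
\begin{equation}\label{e:codim}
\gamma_m(\mathcal S_\varrho)\leq C\varrho^k .
\end{equation}

Let ${\bf g}$ be an $m\times(k+1)$ matrix with independent standard Gaussian entries. For $\eta\in\mathbb S^k$ put $\psi(\eta)=\Delta({\bf g}O_\eta)$, where the columns of $O_\eta$ form any orthonormal basis of $\eta^\perp$. The vector $O_\eta\zeta$ has the law of $(I-\eta\eta^T)\zeta'$, with $\zeta'$ standard Gaussian in $\R^{k+1}$. So $\psi$ is the restriction of a polynomial of degree at most $2q_1$. Call $\eta$ {\it bad} if it lies in the exceptional set of Lemma \ref{l:sphere} for $\psi$, with $C_0=C_0(k,2q_1)$.

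Let $\eta_1,\dots,\eta_k$ be independent uniform points of $\mathbb S^k$, independent of ${\bf g}$. Conditioning on ${\bf g}$, we obtain
\begin{equation}\label{e:allbad}
P[\eta_1,\dots,\eta_k\mbox{ are all bad}]\leq(C_0\varrho)^k .
\end{equation}

Now condition on $\eta_1,\dots,\eta_k$ instead. Choose a unit vector $\omega\in\R^{k+1}$ orthogonal to all of them, and put $x={\bf g}\omega$. For a fixed $j$, complete $(\omega,\eta_j)$ to an orthonormal basis $(\omega,\eta_j,o_2,\dots,o_k)$. The vectors $x$, $g={\bf g}\eta_j$ and $g_l={\bf g}o_l$ are independent and standard Gaussian, and
\[
T_\theta:=\psi(\eta_j\cos\theta-\omega\sin\theta)=\Delta(x_\theta,g_2,\dots,g_k).
\]
Condition also on $x$, and suppose that $x\in\mathcal S_\varrho$. For some $|\theta|\leq\varrho$, the non-negative Gaussian polynomial $T_\theta$ has mean $\mu>C_1E[T_0]$. By \eqref{e:cw} and Markov's inequality,
\[
P[T_\theta\leq C_1^{-1/2}\mu]\leq Cq_1C_1^{-1/(2q_1)},\qquad
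P[C_0T_0\geq C_1^{-1/2}\mu]\leq C_0C_1^{-1/2}.
\]
Outside these two events $T_\theta>C_0T_0$, so that $\eta_j$ is bad. Choose $C_1=C_1(k,q)$ so large that the two bounds add up to at most $1/(2k)$. Given $x\in\mathcal S_\varrho$, all the $\eta_j$ are then bad with probability at least $1/2$. The left-hand side of \eqref{e:allbad} is therefore at least $\gamma_m(\mathcal S_\varrho)/2$, and \eqref{e:codim} follows.

\smallskip
\noindent{\it Step 3: derivatives.} Fix $x\notin\mathcal S_\varrho$, and let $\Theta$ be either $\bar\Delta$ or $\bar K$. The map $\varphi(\theta)=\Theta(x_\theta)$ is a trigonometric polynomial of degree at most $q_1$ with random coefficients, and $E|\varphi(\theta)|\leq C\bar\Delta(x)$ for $|\theta|\leq\varrho$. Interpolation at $2q_1+1$ equally spaced points of $[-\varrho,\varrho]$ gives
\[
E|\varphi^{(j)}(0)|\leq C\varrho^{-j}\bar\Delta(x),\qquad j\leq J.
\]
Now $\varphi^{(j)}(0)$ is a polynomial in $g$ of degree at most $j$, and its part of degree $j$ is $D^j\Theta(x)[g,\dots,g]$. Projecting on the $j$th chaos and comparing the $L^2$ and $L^1$ norms, we get $|D^j\Theta(x)|\leq C\varrho^{-j}\bar\Delta(x)$.

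By the quotient rule, the smooth fields $\Pi_\varepsilon=\bar K/(\bar\Delta+\varepsilon)$ satisfy $|D^j\Pi_\varepsilon|\leq C\varrho^{-j}$ outside $\mathcal S_\varrho$, uniformly in $\varepsilon>0$. This holds for every $\varrho\in(0,1]$. Since $k>Js$, \eqref{e:codim} yields $\|\Pi_\varepsilon\|_{J,s}\leq C$. Finally $\Pi_\varepsilon\to\Pi$ in $L^s$ as $\varepsilon\to0$, and the bound passes to $\Pi$ by weak compactness.\qed

\section{Proof of Theorem \ref{t:1}}\label{s:proof}

\noindent({\it Upper bounds}) Inequality \eqref{e:main} is homogeneous in $Q$, so in proving it we assume that $\tau=1$ and impose nothing on the variance. The goal is then $W_p(Q(X),Q(G))\leq C$. Constants depend only on $d$, $p$ and $B$. We set
\[
\kappa=p+3,\qquad s=64dp\kappa,
\]
so that $\|X_i\|_{2s}\leq B$.

\smallskip
\noindent{\it Step 1: smooth variables.} Let $h=H_\ell/\sqrt{\ell!}$, where the even integer $\ell$ is so large that $E[h(N)^3]=\binom{\ell}{\ell/2}^{3/2}\geq8B^3$. Call a random variable {\it smooth} if it has the form
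\[
\alpha\,\xi+\vartheta\,h(\xi'),\qquad |\vartheta|\leq\tfrac12,\quad\alpha=\sqrt{1-\vartheta^2},
\]
with $\xi,\xi'$ independent standard Gaussian variables. Such a variable is centered, with unit variance and third moment $\vartheta^3E[h(N)^3]$. Each $G_i$ is smooth, and we can choose independent smooth variables $X_i'$ with the same first three moments as $X_i$. We shall pass from $X$ to $X'$, and then from $X'$ to $G$. An intermediate law with a Gaussian component and three matching moments is used in the same way in \cite{GZ}.

Let $\Lambda$ be independent of everything else, with density $\lambda(y)=c(1+y^2)^{-p}$. Then $\|\Lambda\|_p<\infty$ and, for each fixed $j$,
\begin{equation}\label{e:lambda}
|\lambda^{(j)}|\leq C\lambda,\qquad|(1/\lambda)^{(j)}|\leq C/\lambda,\qquad\lambda(y+z)\leq C(1+z^2)^p\lambda(y).
\end{equation}

Both passages rely on the next proposition, whose setting is as follows. The variables $Z_1,\dots,Z_n$ are independent, and each $Z_i$ is either $X_i$ or smooth. We fix $S\subset\{1,\dots,n\}$ such that $Z_i=\alpha_i\xi_i+\vartheta_ih(\xi_i')$ is smooth for all $i\in S$, and we write
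\[
F=Q(Z),\qquad Y=F+\Lambda,\qquad a_i=\partial_iQ(Z),\qquad u=\sum_{i\in S}\Inf_i .
\]
By multilinearity, $a_i$ and $Y-Z_ia_i$ do not depend on $Z_i$, and $E[a_i^2]=\Inf_i\leq1$.

For $i\in S$, let $U_i$ and $U_i'$ be independent of $(Z,\Lambda)$, each distributed as $X_i$ or as a smooth variable. We assume that they have the same moments up to order $\nu-1$, where $\nu\in\{3,4\}$. Put
\[
\mathcal E(f)=\sum_{i\in S}E\big[f(Y+(U_i-Z_i)a_i)-f(Y+(U_i'-Z_i)a_i)\big].
\]

\begin{prop}\label{p:step}
In each of the following cases, there is a random variable $V$ such that $\mathcal E(f)=E[f'(Y)V]$ for every test function $f$, and which obeys the stated bound.
\begin{enumerate}
\item[\rm(a)] If $\nu=3$ and $S=\{1,\dots,n\}$, then $\|V\|_p\leq C$.
\item[\rm(b)] If $\nu=4$, then $\|V\|_p\leq C\min\{u,\,u^{-1/(64dp)}\}$.
\end{enumerate}
\end{prop}

We prove this in Steps 2--5. The operators $D$ and $\delta$ act on $(\xi_i,\xi_i')_{i\in S}$, all other variables being frozen. The inequalities of Section \ref{s:pre} are applied conditionally on the frozen variables, and then integrated.

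\smallskip
\noindent{\it Step 2: an exact form of the error.} Expand $f$ around $Y-Z_ia_i$. The terms of order less than $\nu$ cancel. The remainder attached to $U_i$ is
\[
\int_0^1\frac{(1-v)^{\nu-1}}{(\nu-1)!}\,E\big[U_i^\nu a_i^\nu f^{(\nu)}(Y+(vU_i-Z_i)a_i)\big]dv .
\]
A change of variable in $\Lambda$ absorbs the shift in the argument, and we get
\begin{equation}\label{e:swap}
\mathcal E(f)=\sum_{i\in S}E\big[f^{(\nu)}(Y)\,a_i^3\,b_i\big],\qquad b_i=\mu_i(\Lambda,a_i,Z_ia_i),
\end{equation}
where
\[
\mu_i(y,a,z)=\frac{a^{\nu-3}}{\lambda(y)}\int_0^1\frac{(1-v)^{\nu-1}}{(\nu-1)!}
E\big[U_i^\nu\lambda(y+z-vU_ia)-(U_i')^\nu\lambda(y+z-vU_i'a)\big]dv .
\]
By \eqref{e:lambda}, the function $\mu_i$ and its partial derivatives of order at most 3 are bounded by $C(1+a^2+z^2)^{p+1}$, uniformly in $y$. Introduce
\[
\beta_i=1+\sum_{j=0}^3\big(|D^ja_i|^2+|D^j(Z_ia_i)|^2\big).
\]
The chain rule gives
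\begin{equation}\label{e:b}
|D^ja_i|\leq\beta_i^{1/2},\qquad|D^j\partial_\Lambda^lb_i|\leq C\beta_i^{p+1+j/2},\qquad j+l\leq3 .
\end{equation}
Both $a_i$ and $Z_ia_i$ are multilinear in $Z$, with second moment $\Inf_i$. They have degree at most $d\ell$ in the Gaussian variables. Hence \eqref{e:hyp} yields
\begin{equation}\label{e:beta}
\|\beta_i-1\|_s\leq C\,\Inf_i .
\end{equation}

\smallskip
\noindent{\it Step 3: integrating the error by parts twice.} Apply Proposition \ref{p:div} to $A=DF$, with Sobolev indices as large as needed below; they depend only on $d,p,B$. Let $w_i$ be the row of $\Pi$ corresponding to $\xi_i$, divided by $\alpha_i$. Since $\partial F/\partial\xi_i=\alpha_ia_i$, we have
\[
a_i=\langle w_i,DF\rangle,\qquad\mbox{and so}\qquad a_i\,f^{(j+1)}(Y)=\langle w_i,Df^{(j)}(Y)\rangle,\qquad i\in S.
\]
The $w_i$ do not depend on $\Lambda$. By \eqref{e:ipp}, $\delta(a_i^2b_iw_i)=a_ic_i$, where
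\[
c_i=a_ib_i\,\delta w_i-\langle w_i,\,2b_iDa_i+a_iDb_i\rangle .
\]
The first integration by parts thus leaves a factor $a_i$, which allows a second one:
\[
E[f^{(\nu)}(Y)a_i^3b_i]=E[f^{(\nu-1)}(Y)a_ic_i]=E[f^{(\nu-2)}(Y)\,\delta(c_iw_i)] .
\]
Summing over $i$, we obtain
\begin{equation}\label{e:R}
\mathcal E(f)=E[f^{(\nu-2)}(Y)R],\qquad R=\delta\Big(\sum_{i\in S}c_iw_i\Big).
\end{equation}

The point is that $R$ is quadratic in the fields $w_i$. Let $\Phi_i=(D^jw_i,D^j\delta w_i)_{0\leq j\leq2}$ and $\Phi=(\Phi_i)_{i\in S}$. Put $J=2d\ell p\kappa+2$. Proposition \ref{p:div} and \eqref{e:meyer} give
\begin{equation}\label{e:Phi}
\|\Phi\|_{J,8p}\leq C .
\end{equation}
By \eqref{e:b}, $|D^j\partial_\Lambda^l(c_iw_i)|\leq C|\Phi_i|^2\beta_i^\kappa$ for $j+l\leq2$. Another use of \eqref{e:meyer} shows that
\begin{equation}\label{e:Rbound}
\|R\|_{r}+\|DR\|_r+\|\partial_\Lambda R\|_r\leq C\|\Xi\|_r\quad\mbox{for }r\in\{p,2p\},\qquad
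\Xi=\sum_{i\in S}|\Phi_i|^2\beta_i^\kappa .
\end{equation}

\smallskip
\noindent{\it Step 4: proof of {\rm(a)}.} Take $V=R$. All the $Z_i$ are smooth, so $\beta_i^{p\kappa}$ is a Gaussian polynomial of degree at most $J-2$. Its $L^2$ norm is bounded, by \eqref{e:beta}. Jensen's inequality gives $\Xi^{2p}\leq|\Phi|^{4p-2}\sum_i|\Phi_i|^2\beta_i^{2p\kappa}$. By Cauchy--Schwarz, Lemma \ref{l:mult} and \eqref{e:Phi},
\[
E[\Xi^p]^2\leq E\big[|\Phi|^{4p-2}\big]\sum_i\|\beta_i^{p\kappa}\Phi_i\|_2^2\leq C\sum_i\|\Phi_i\|_{J,2}^2\leq C .
\]

\smallskip
\noindent{\it Step 5: proof of {\rm(b)}.} If $u\leq1$, integrate \eqref{e:swap} by parts three times in $\Lambda$. This produces a variable $V$ with $|V|\leq C\sum_{i\in S}|a_i|^3\beta_i^{p+1}$. Hence $\|V\|_p\leq C\sum_{i\in S}\Inf_i^{3/2}\leq Cu$.

Assume now that $u>1$. By \eqref{e:beta}, $E[\max_{i\in S}(\beta_i-1)^s]\leq Cu$. Together with \eqref{e:Phi}, this gives
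\begin{equation}\label{e:Xi}
\|\Xi\|_{2p}\leq\|\Phi\|_{8p}^2\,\big\|\max_{i\in S}\beta_i\big\|_{4p\kappa}^\kappa\leq Cu^{\kappa/s}=Cu^{1/(64dp)} .
\end{equation}
It remains to remove one derivative from $f''$ in \eqref{e:R}. We use the regularisation of Nourdin and Poly \cite{NPoly}. Let $\Gamma=|DF|^2$ and
\[
w=\frac{DF}{\Gamma+u^{3/4}},\qquad\chi=\frac{u^{3/4}}{\Gamma+u^{3/4}},
\]
so that $\langle w,DF\rangle+\chi=1$. Integrate the first term by parts in the Gaussian variables, and the second in $\Lambda$. We find $\mathcal E(f)=E[f'(Y)V]$, with
\[
V=\delta(Rw)-\chi\Big(\partial_\Lambda R+\frac{\lambda'(\Lambda)}{\lambda(\Lambda)}R\Big).
\]
By \eqref{e:meyer}, \eqref{e:Rbound} and \eqref{e:Xi},
\begin{equation}\label{e:V}
\|V\|_p\leq Cu^{1/(64dp)}\big(\|w\|_{2p}+\|Dw\|_{2p}+\|\chi\|_{2p}\big).
\end{equation}
Since $\Gamma=\sum_{i\in S}(\alpha_i^2+\vartheta_i^2h'(\xi_i')^2)a_i^2$, we have $\|D^2F\|_{2p}\leq C\|DF\|_{2p}\leq C\sqrt u$. Moreover $|w|\leq u^{-3/8}$ and $|Dw|\leq3u^{-3/4}|D^2F|$. The first two norms in \eqref{e:V} are therefore at most $Cu^{-1/4}$.

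For the third norm, take new independent standard Gaussian variables $(g_i)_{i\in S}$ and set
\[
\widetilde Q=u^{-1/2}\sum_{i\in S}g_ia_i .
\]
This is a multilinear polynomial in $(g,Z)$, with degree at most $d$, unit variance and influences at most $d/u$. Note that $\sum_{i\in S}a_i^2\leq2\Gamma$. On the event $\{\Gamma\leq u^{7/8}\}$, Chebyshev's inequality thus shows that $|\widetilde Q|\leq2u^{-1/16}$ with conditional probability at least $1/2$. By \eqref{e:moo} and \eqref{e:cw},
\[
P[\Gamma\leq u^{7/8}]\leq2P\big[|\widetilde Q|\leq2u^{-1/16}\big]\leq C\big(u^{-1/(6d+2)}+u^{-1/(16d)}\big)\leq Cu^{-1/(16d)} .
\]
Hence $\|\chi\|_{2p}\leq u^{-1/8}+Cu^{-1/(32dp)}$. Inserting these bounds in \eqref{e:V} proves (b), and Proposition \ref{p:step} is established.

\smallskip
\noindent{\it Step 6: interpolation.} Let $(U,U')$ be one of the pairs of vectors $(G,X')$ and $(X',X)$, with $U$ and $U'$ independent. For $T\subset\{1,\dots,n\}$, let $Z^T$ agree with $U$ on $T$ and with $U'$ outside $T$. Write $\phi(T)=E[f(Q(Z^T)+\Lambda)]$.

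Let $T_t$ be an independent random set that contains each index independently with probability $t$, and put $Y_t=Q(Z^{T_t})+\Lambda$. The distribution function of $Y_t$ is polynomial in $t$ and has a smooth positive density, so Lemma \ref{l:flow} applies. For $0<t<1$,
\begin{equation}\label{e:russo}
\frac d{dt}E[f(Y_t)]=E\sum_{i=1}^n\big[\phi(T_t\cup\{i\})-\phi(T_t\setminus\{i\})\big]
=\frac1t\,E\sum_{i\in T_t}\big[\phi(T_t)-\phi(T_t\setminus\{i\})\big].
\end{equation}

Take first $(U,U')=(G,X')$. Given $T_t$, the first sum in \eqref{e:russo} is $\mathcal E(f)$ in case (a), formed with $Z=Z^{T_t}$ and with fresh copies of $U_i,U_i'$. Lemma \ref{l:flow} gives $W_p(Y_0,Y_1)\leq C$.

Take next $(U,U')=(X',X)$. Given $T_t$, the second sum in \eqref{e:russo} is $\mathcal E(f)$ in case (b), with $S=T_t$. Let $\mathcal I=\sum_{i=1}^n\Inf_i$. The random variable $u=\sum_{i\in T_t}\Inf_i$ has mean $t\mathcal I$ and variance at most $t\mathcal I$. Using the mean if $t\mathcal I\leq1$, and Chebyshev's inequality otherwise, we get
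\[
E\big[\min\{u,u^{-1/(64dp)}\}^p\big]\leq C\min\{t\mathcal I,\,(t\mathcal I)^{-1/(64d)}\}.
\]
Therefore
\[
W_p(Y_0,Y_1)\leq C\int_0^\infty\min\{v^{1/p},v^{-1/(64dp)}\}\,\frac{dv}v\leq C .
\]
Adding $\Lambda$ moves any law by at most $\|\Lambda\|_p$ in $W_p$. The triangle inequality now proves \eqref{e:main}.

\smallskip
\noindent{\it Step 7: the Kolmogorov distance.} Return to the normalisation ${\rm Var}\,Q(G)=1$. For $\varepsilon>0$, an optimal coupling, \eqref{e:cw} and \eqref{e:main} give
\[
d_{Kol}(Q(X),Q(G))\leq\sup_yP\big[|Q(G)-y|\leq\varepsilon\big]+C\varepsilon^{-p}\tau^{p/2}\leq C\big(\varepsilon^{1/d}+\varepsilon^{-p}\tau^{p/2}\big).
\]
The choice $\varepsilon=\tau^{dp/(2dp+2)}$ yields \eqref{e:kol}.

\medskip

\noindent({\it Lower bounds}) Let the inputs be Rademacher variables. For $Q(x)=n^{-1/2}\sum_ix_i$ we have $\tau=1/n$, and $Q(X)$ lives on a lattice of span $2\sqrt\tau$. The mean distance from $N$ to this lattice is at least $c\sqrt\tau$, so $W_1\geq c\sqrt\tau$. Since $Q(X)$ has an atom of mass at least $c\sqrt\tau$, this also settles the Kolmogorov bound for $d=1$.

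For $d\geq2$ we follow the example of Kane \cite{Kane17}. Write $x^d=\sum_{j=0}^d\omega_jH_j(x)$ and set
\[
Q_n(x_0,\dots,x_n)=\varepsilon x_0+\sum_{j=0}^d\omega_j\,j!\,n^{-j/2}e_j(x_1,\dots,x_n),\qquad0<\varepsilon<1 .
\]
For large $n$, the maximal influence is $\varepsilon^2$ and the variance lies between two positive constants depending only on $d$. By Newton's identities, the law of large numbers and the central limit theorem, $Q_n(X)$ converges in law to $N^d+\varepsilon X_0$ and $Q_n(G)$ to $N^d+\varepsilon G_0$. Here $N$ is independent of $X_0$ and $G_0$, and both limits have continuous distribution functions.

Put $\psi(y)={\rm sign}(y)|y|^{1/d}$ if $d$ is odd, and $\psi(y)=2\max(y,0)^{1/d}$ if $d$ is even. As $\varepsilon\to0$,
\[
\varepsilon^{-1/d}\big(P[N^d\leq\varepsilon y]-P[N^d\leq0]\big)\longrightarrow\psi(y)/\sqrt{2\pi},
\]
and the left-hand side is bounded by $|y|^{1/d}$ in absolute value. By dominated convergence,
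\[
\liminf_{\varepsilon\to0}\ \varepsilon^{-1/d}\lim_{n\to\infty}d_{Kol}(Q_n(X),Q_n(G))\geq\frac1{\sqrt{2\pi}}\sup_y\big|E[\psi(y-X_0)]-E[\psi(y-G_0)]\big| .
\]
The supremum is positive, because the second expectation is smooth in $y$ while the first is not differentiable at $y=1$. Normalising $Q_n$ to unit variance completes the proof.\qed

\section{Application to the normal approximation of homogeneous sums}\label{s:app}

Suppose now that $Q$ is homogeneous of degree $d\geq2$, with ${\rm Var}\,Q(G)=1$. The variable $Q(X)$ is then called a {\it homogeneous sum}, and $Q(G)$ belongs to the $d$th Wiener chaos. The quantitative de Jong theorem of D\"obler and Peccati, which refines earlier estimates from \cite{NPR}, gives the following bound.

\begin{thm}[See \cite{DP}]
If the $X_i$ have finite fourth moments, then
\[
W_1(Q(X),N)\leq C(d)\Big(\sqrt{|E[Q(X)^4]-3|}+\sqrt\tau\Big).
\]
\end{thm}

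For Gaussian inputs, the exact rate is known from \cite{NP15} to be
\[
{\bf M}(F)=\max\big\{|E[F^3]|,\ |E[F^4]-3|\big\}.
\]
Transferring this rate by means of Theorem \ref{t:moo} would cost $\tau^{1/6}$ or $\tau^{1/4}$. Theorem \ref{t:1} does it at the cost $\sqrt\tau$.

\begin{prop}\label{p:app}
Assume that $\max_i\|X_i\|_{3584d}\leq B$. There are constants $c,C>0$, depending only on $d$ and $B$, such that
\[
W_1(Q(X),N)\leq C\big({\bf M}(Q(X))+\sqrt\tau\big)
\]
and, whenever ${\bf M}(Q(X))+\sqrt\tau\leq c$,
\[
W_1(Q(X),N)\geq c\,{\bf M}(Q(X))-C\sqrt\tau .
\]
\end{prop}
{\it Proof}. Let $F=Q(G)$. The proof of \cite[Theorem 1.2]{NP15} establishes two estimates, with constants depending only on $d$. The first is
\[
E\Big|E\big[1-\tfrac1d|DF|^2\ \big|\ F\big]\Big|\leq C\,{\bf M}(F),
\]
and its left-hand side dominates $W_1(F,N)$ by Stein's method \cite[Chapter 5]{NP12}. The second holds when ${\bf M}(F)$ is small enough:
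\[
\max\big\{|E[\cos F-\cos N]|,\ |E[\sin F-\sin N]|\big\}\geq c\,{\bf M}(F).
\]
Its left-hand side is at most $W_1(F,N)$.

By \eqref{e:main} with $p=4$, we have $W_4(Q(X),F)\leq C\sqrt\tau$. Both variables have bounded fourth moments, so H\"older's inequality gives $|{\bf M}(Q(X))-{\bf M}(F)|\leq C\sqrt\tau$. The triangle inequality yields both assertions.\qed

In particular, along any sequence of such sums for which ${\bf M}(Q(X))\to0$ and $\sqrt\tau=o({\bf M}(Q(X)))$, the distance $W_1(Q(X),N)$ has exactly the order of ${\bf M}(Q(X))$, even when the inputs are discrete.

\begin{thebibliography}{99}

\bibitem{Bobkov} S.G. Bobkov (2018). Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. {\it Probab. Theory Relat. Fields} {\bf 170}, 229--262.

\bibitem{CW} A. Carbery and J. Wright (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. {\it Math. Res. Lett.} {\bf 8}, 233--248.

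\bibitem{CCKK} V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

\bibitem{DRVW} A. Deshpande, L. Rademacher, S. Vempala and G. Wang (2006). Matrix approximation and projective clustering via volume sampling. {\it Theory Comput.} {\bf 2}, 225--247.

\bibitem{DP} C. D\"obler and G. Peccati (2017). Quantitative de Jong theorems in any dimension. {\it Electron. J. Probab.} {\bf 22}, paper 2.

\bibitem{GZ} Z. Gao and W. Zhang (2026). Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.

\bibitem{GT} F. G\"otze and A.N. Tikhomirov (2002). Asymptotic distribution of quadratic forms and applications. {\it J. Theoret. Probab.} {\bf 15}, 423--475.

\bibitem{HAO} K.H. Huang, M. Austern and P. Orbanz (2024). Gaussian universality for approximately polynomial functions of high-dimensional data. arXiv:2403.10711.

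\bibitem{Kane14} D.M. Kane (2014). The correct exponent for the Gotsman--Linial conjecture. {\it Comput. Complexity} {\bf 23}, 151--175.

\bibitem{Kane17} D.M. Kane (2017). A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions. {\it Ann. Probab.} {\bf 45}(3), 1612--1679.

\bibitem{LM} M.E. Lopes and R. Masini (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

\bibitem{MPS} P. Mansanarez, G. Poly and Y. Swan (2025). Edgeworth expansion on Wiener chaos. arXiv:2510.14002.

\bibitem{MOO} E. Mossel, R. O'Donnell and K. Oleszkiewicz (2010). Noise stability of functions with low influences: invariance and optimality. {\it Ann. of Math.} {\bf 171}(1), 295--341.

\bibitem{NP12} I. Nourdin and G. Peccati (2012). {\it Normal approximations with Malliavin calculus: from Stein's method to universality}. Cambridge University Press.

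\bibitem{NP15} I. Nourdin and G. Peccati (2015). The optimal fourth moment theorem. {\it Proc. Amer. Math. Soc.} {\bf 143}(7), 3123--3133.

\bibitem{NPR} I. Nourdin, G. Peccati and G. Reinert (2010). Invariance principles for homogeneous sums: universality of Gaussian Wiener chaos. {\it Ann. Probab.} {\bf 38}(5), 1947--1985.

\bibitem{NPoly} I. Nourdin and G. Poly (2013). Convergence in total variation on Wiener chaos. {\it Stochastic Process. Appl.} {\bf 123}(2), 651--674.

\bibitem{Nualart} D. Nualart (2006). {\it The Malliavin calculus and related topics}. Second edition, Springer.

\bibitem{OD} R. O'Donnell (2014). {\it Analysis of Boolean functions}. Cambridge University Press.

\bibitem{OV} F. Otto and C. Villani (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. {\it J. Funct. Anal.} {\bf 173}, 361--400.

\bibitem{Rio} E. Rio (2009). Upper bounds for minimal distances in the central limit theorem. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 45}(3), 802--817.

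\bibitem{Rotar} V.I. Rotar' (1979). Limit theorems for polylinear forms. {\it J. Multivariate Anal.} {\bf 9}(4), 511--530.

\end{thebibliography}

\end{document}
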